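\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\TCH}{\operatorname{TCH}}
\newcommand{\Tz}{\operatorname{Tz}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\dlog}{d\log}

\begin{document}
\title{de Rham-Witt sheaves via algebraic cycles on ramified regular schemes}
\author{Claude}
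\date{Autonomous unpublished manuscript}

\begin{abstract}
Krishna and Park identified the big de Rham-Witt forms of a regular semi-local algebra over a field with its additive higher Chow groups in the Milnor range. We extend this to regular affine schemes over a Dedekind base of mixed characteristic, allowing arbitrary ramification. The one restriction is that each local ring of mixed characteristic $(0,p)$ be essentially smooth over a regular local ring of dimension at most $p$. This covers all regular affine arithmetic surfaces. Without the restriction, we construct the comparison map and reduce its bijectivity to a vanishing statement for Bloch's higher Chow groups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Bloch and Esnault \cite{BE} described the absolute differential forms of a field by additive $0$-cycles, and R\"ulling \cite{Ru} did the same for its big de Rham-Witt complex. Krishna and Park \cite[Theorem 1.1]{KP} proved that
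\[
\W_m\Omega^{n-1}_R\simeq \TCH^n(R,n;m)
\]
for every regular semi-local algebra $R$ essentially of finite type over a field. Related descriptions were found by R\"ulling-Saito \cite{RS}, Koizumi-Miyazaki \cite{KM} and Park \cite{Pa}. All of these require a base field.

Both sides make sense for arithmetic rings, where the de Rham-Witt forms carry torsion that measures ramification. Two steps of \cite{KP} break down there. Injectivity is proved by restriction to the function field, which loses this torsion. Surjectivity rests on a moving lemma which needs smoothness over the base. Regularity is in general no substitute for smoothness in such arguments: Gersten injectivity for $K$-theory fails for ramified regular local rings \cite{Fe}, even integrally and in dimension two \cite{OA}. We show that the isomorphism nevertheless persists for a large class of ramified rings, including all those of dimension two.

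\subsection{The main result}
Let $\Lambda$ be a field, or a Dedekind domain of characteristic zero whose maximal ideals have residue fields of positive characteristic. We write $\W_m\Omega^\bullet_R$ for the absolute big de Rham-Witt complex of Hesselholt \cite{He}.

A polynomial $f\in 1+tR[t]$ defines a Witt vector $w(f)\in\W_m(R)$, with $w(1-at^i)=V_i[a]$. For $b_1,\dots,b_{n-1}\in R^\times\cup\{t^{-1}\}$, let $Z(f;b_1,\dots,b_{n-1})$ be the additive cycle $\{f(t)=0,\ y_i=b_i\}$.

\begin{thm}\label{thm:main}
Let $R$ be a regular $\Lambda$-algebra essentially of finite type, and let $m,n\ge1$.
\begin{enumerate}
\item For $R$ and its localizations there are unique homomorphisms
\[
\tau^R_{n,m}\colon \W_m\Omega_R^{n-1}\to\TCH^n(R,n;m)
\]
which commute with localization and satisfy, for units $b_i$,
\begin{equation}\label{eq:gen}
\begin{aligned}
w(f)\,\dlog[b_1]\cdots\dlog[b_{n-1}]&\mapsto Z(f;b_1,\dots,b_{n-1}),\\
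dw(f)\,\dlog[b_2]\cdots\dlog[b_{n-1}]&\mapsto Z(f;t^{-1},b_2,\dots,b_{n-1}).
\end{aligned}
\end{equation}
\item Assume that each local ring of $R$ of mixed characteristic $(0,p)$ is essentially smooth over a regular local ring of dimension at most $p$, essentially of finite type over $\Lambda$. Then $\tau^R_{n,m}$ is an isomorphism, and $\TCH^q(R,n;m)=0$ for $q>n$.
\end{enumerate}
\end{thm}

The statement is integral, holds for each modulus $m$, and includes $p=2$. The ring need not be semi-local. Over a field the hypothesis in (2) is empty, and $\tau$ is the map of \cite{KP}. The hypothesis also holds for:
\begin{itemize}
\item every regular $R$ of dimension at most two;
\item every regular $R$ of dimension $d\ge1$ in which $(d-1)!$ is invertible;
\item smooth algebras of any dimension over $\Lambda[x_1,\dots,x_r]/(x_1\cdots x_r-\pi)$, where $\Lambda$ is a discrete valuation ring with uniformizer $\pi$ and $1\le r\le p$.
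\end{itemize}

We expect that (2) holds for all regular $R$, but we do not prove this. We do show that the only missing input is a statement about ordinary higher Chow groups.

\begin{thm}\label{thm:crit}
The conclusion of Theorem \ref{thm:main}(2) holds whenever every local ring $B$ of mixed characteristic $(0,p)$ which is essentially smooth over $R$ satisfies
\begin{equation}\label{eq:V}
\CH^j(B,i)\otimes\Zp=0\qquad\text{for } j-i\ge p.
\end{equation}
\end{thm}

For $i=0$, condition \eqref{eq:V} is a case of the question of Claborn and Fossum \cite{CF} on the Chow groups of regular local rings.

\subsection{Applications}
For rings as in Theorem \ref{thm:main}(2), we obtain arbitrary pull-backs and Galois descent for the Milnor range, and trace maps on absolute de Rham-Witt forms. We also find ramified regular local rings whose additive higher Chow groups do not inject into those of the fraction field. See \S\ref{sec:appl}.

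\subsection{Outline of proofs}
In \S\ref{sec:add} we construct a cubical ring $A_\bullet$ of localized polynomial rings over $R$, whose ordinary higher Chow groups compute the additive higher Chow groups of $R$. This requires a localization theorem with modulus. Its proof combines the blow-ups of faces of Bloch \cite{Bl2} and Levine \cite{Le} with translation by a high power of $t$, a device used by Kai \cite{Ka}.

After inverting the coordinates, the rings $A_s$ become localizations of singular toric local rings. In \S\ref{sec:toric} we reduce their vanishing above the Milnor range to that of smooth local $R$-algebras. The induction is modelled on Gubeladze's pyramidal descent \cite{Gu}.

The smooth local $R$-algebras are treated in \S\ref{sec:local}. The theorem of Bhatt and Mathew \cite{BM} confines the difference between Bloch's complex and lisse motivic cohomology to $p$ consecutive degrees. Adams operations then show that the difference is zero, in the manner of Thomason's proof of purity \cite{Th}.

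What remains is a computation with symbols. It is done in \S\ref{sec:MK}, and is a mixed characteristic version of \cite[\S4]{RS}. The pieces are assembled in \S\ref{sec:proof}.

\section{Milnor $K$-theory and de Rham-Witt complex}\label{sec:MK}

\subsection{Conventions}
For a ring $B$, let $K^M_*(B)$ be the tensor algebra of $B^\times$ modulo the relations $\{a,1-a\}=\{a,-a\}=0$. For a local ring with infinite residue field, this agrees with the usual and with the improved Milnor $K$-theory. We put $\lambda=m+1$. In this section $p$ is a prime and all rings are $\Zp$-algebras.

\subsection{The de Rham-Witt complex}
We use the following facts from \cite{He}, \cite{HM} and, for $p=2$, \cite{Co}. See also \cite[\S\S1--2]{Ru}.
\begin{enumerate}
\item[(W1)] Put $\iota=\dlog[-1]$. Then $2\iota=0$, $dd=\iota d$, $d[a]d[a]=\iota[a]d[a]$ and $V_id=i\,dV_i$. The forms $\dlog[a]$ are closed and fixed by all $F_k$. The functor $\W_m\Omega^j$ commutes with filtered colimits and \'etale base change, and $\W_1\Omega^j=\Omega^j$.
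\item[(W2)] The kernel of $\W_m\Omega^\bullet_R\to\W_m\Omega^\bullet_{R/I}$ is the ideal generated by $\W_m(I)$ and $d\W_m(I)$. The kernel of $\W_i\Omega^j_R\to\W_{i-1}\Omega^j_R$ is $V_i\Omega^j_R+dV_i\Omega_R^{j-1}$. Both maps are onto.
\item[(W3)] The maps $F_e$, for $e\le m$ prime to $p$, decompose $\W_m\Omega^j$ into $p$-typical groups $W_r\Omega^j$. The group $W_r\Omega^j_{R[t^{\pm1}]}$ is the direct sum, over $a\in\Z[1/p]$, of
\begin{align*}
&[t]^aW_r\Omega^j_R\oplus[t]^a\dlog[t]\,W_r\Omega_R^{j-1}&&(a\in\Z),\\
&V^u([t]^bW_{r-u}\Omega^j_R)\oplus dV^u([t]^bW_{r-u}\Omega_R^{j-1})&&(a=b/p^u,\ u>0,\ p\nmid b).
\end{align*}
Each summand is isomorphic to its group of coefficients. For $R[t]$ one takes $W_r\Omega_R^j$ and the terms with $a>0$.
\item[(W4)] $W_r\Omega^1_{\Zp}=\bigoplus_{u<r}\Z/p^u\cdot dV^u(1)$, and $W_r\Omega^j_{\Zp}=0$ for $j\ge2$.
\end{enumerate}

By (W3), the ring $\W_m\Omega^\bullet_{R[t^{\pm1}]}$ is graded by rational \emph{weights}. Here $V_i[at^k]$ has weight $k/i$, the differential preserves weights, and $F_k$ multiplies them by $k$.

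Put $A=(1+tR[t])^{-1}R[t]$. By (W2), reduction modulo $t^N$ affects only weights $\ge N/m$. So every form on $A$, and hence on $A[1/t]$, has an expansion by weights. We define $\rho(\omega)\in\W_m\Omega_R^{n-1}$, for $\omega\in\W_m\Omega^n_{A[1/t]}$, by writing its weight one part as
\[
[t]\,\omega'-d[t]\,\rho(\omega),\qquad \omega'\in\W_m\Omega^n_R.
\]

\begin{lem}\label{lem:res}
\begin{enumerate}
\item For $f\in1+tR[t]$ we have $\rho(\dlog[f])=w(f)$. The weight one part of $\dlog[f]\dlog[t^{-1}]$ is $-d[t]\,dw(f)$.
\item For every $B$, the map $\dlog\colon K^M_j(B)\to\W_m\Omega^j_B$ is well defined.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $[t]\omega-d[t]w$ be the weight one part of $\dlog[f]$. Applying $F_k$ and restricting to $\Omega^1$ shows that the $k$-th ghost component of $w$ is the coefficient of $t^k$ in $-tf'/f$. Thus $w=w(f)$ if $R$ is torsion-free, and in general by naturality. As $\dlog[f]$ is closed, $\omega=\iota w-dw$. Multiplying by $-[t]^{-1}d[t]$ gives the second claim.

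(2) The relation $\{a,-a\}$ follows from (W1). It remains to show that $\omega=\dlog[1-t]\dlog[t]$ vanishes over $\Zp[t^{\pm1},(1-t)^{-1}]$. A form on this ring is determined by its expansion, since $[1-t]$ has an invertible expansion.

Only positive weights occur in $\omega$. The weight one part is zero by (1), for every $m$. Since $F_k\omega=\omega$, all parts of integral weight vanish. We may now work $p$-typically. By (W3) and (W4), the part of weight $b/p^u$ is $dV^u([t]^b\beta)$ with $\beta\in W_{r-u}\Omega^1_{\Zp}$. Its image under $F^u$ is $b[t]^{b-1}d[t]\beta$, and this is zero. Hence $\beta=0$.
\end{proof}

\subsection{A presentation by symbols}
Let $U^i\subset K^M_n(A[1/t])$ be generated by the symbols with first entry in $1+t^iA$. Put $G^n_m(R)=U^1/U^{m+1}$. The forms in $\dlog(U^{m+1})$ have weights at least $\lambda/m>1$. So we obtain a map $\rho\colon G^n_m(R)\to\W_m\Omega^{n-1}_R$.

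\begin{prop}\label{prop:symbols}
If $R$ is local with infinite residue field, then $\rho\colon G^n_m(R)\to\W_m\Omega_R^{n-1}$ is an isomorphism.
\end{prop}

\begin{proof}
Put $j=n-1$. Let $\Gamma^j_i(R)$ be the quotient of $\Omega^j_R\oplus\Omega_R^{j-1}$ by the elements $(d\xi,-i\xi)$ and $(0,d\zeta)$.

\textbf{Step 1.} The symbol calculus of \cite[\S4]{BK} gives a surjection $\Omega^j_R\oplus\Omega_R^{j-1}\to U^i/U^{i+1}$. It sends $a\,\dlog\underline b$ to $\{1-at^i,\underline b\}$ on the first summand, and to $\{1-at^i,t^{-1},\underline b\}$ on the second. That calculus uses only that $R$ is additively generated by units, and the relations $\{1-\alpha,\alpha\}=0$ for $\alpha\in t^iA^\times$.

For $a\in R^\times$ we have $\{1-at^i,a\}=i\{1-at^i,t^{-1}\}$, so the elements $(d\xi,-i\xi)$ map to zero. Combining this with $\{t,t\}=\{t,-1\}$ and $\dlog(-1)=0$ in $\Omega^1_R$, so do the elements $(0,d\zeta)$. We get surjections
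\begin{equation}\label{eq:gr}
\Gamma_i^j(R)\to U^i/U^{i+1}\xrightarrow{\rho}\ker(\W_i\Omega^j_R\to\W_{i-1}\Omega^j_R).
\end{equation}
By Lemma \ref{lem:res}, the composite is $(\omega,\xi)\mapsto V_i\omega+dV_i\xi$. By (W1), this formula defines a map on $\Gamma^j_i$ for any ring.

\textbf{Step 2.} We show that this map is injective for $\Zp[x_1^{\pm1},\dots,x_r^{\pm1}]$. It respects the multi-gradings. After a monomial change of variables it suffices to consider degree $(c,0,\dots,0)$ in the source. The variables $x_2,\dots,x_r$ then contribute the same exterior algebra to both sides, so assume $r=1$.

Let $p^e$ be the $p$-part of $\gcd(c,i)$. For $j=0,1,2$ the source is
\[
\Zp,\qquad \Zp^2/(c,-i)\simeq\Zp\oplus\Z/p^e,\qquad \Z/p^e,
\]
and it is zero for $j>2$. By (W3) the target is $N^j\oplus N^{j-1}$, where $N^j=\ker(W_{e+1}\Omega^j_{\Zp}\to W_e\Omega^j_{\Zp})$. By (W4), $N^0=\Zp$, $N^1=\Z/p^e$, and the other $N^j$ vanish. A surjection between isomorphic finitely generated modules is injective.

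Multiplication by $[g]$ on the target corresponds to the operator $(\omega,\xi)\mapsto(g^i\omega-g^{i-1}dg\,\xi,\ g^i\xi)$ on $\Gamma_i^j$, which is bijective for a unit $g$. Clearing denominators, we get injectivity for every localization $P$ of a Laurent polynomial ring in any set of variables. By \eqref{eq:gr} and induction on $m$, the proposition holds for such $P$, if local with infinite residue field.

\textbf{Step 3.} In general, choose surjections $P_0\to R$ and $P_1\to P_0\times_RP_0$ from local rings of this kind. By (W2), $\W_m\Omega^j_R$ is the coequalizer of $\W_m\Omega^j_{P_1}\rightrightarrows\W_m\Omega^j_{P_0}$. So the inverses of $\rho$ for $P_0$ and $P_1$ induce a section of $\rho$ for $R$. This section is onto because $G^n_m(P_0)\to G^n_m(R)$ is.
\end{proof}

\section{Higher Chow groups of regular local rings}\label{sec:local}

\subsection{Recollections}\label{sec:recall}
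In this section and the next, $\Lambda$ is a field or a discrete valuation ring of mixed characteristic. Its residue characteristic is $p\ge0$, and $\Z_{(0)}=\Q$. Schemes are essentially of finite type over $\Lambda$, and cohomology is extended to their limits by continuity. For regular $X$ we put
\[
H^i(X,j)=\CH^j(X,2j-i)\otimes\Zp,\qquad H^+(X)=\bigoplus_{i>j}H^i(X,j),
\]
and we let $z(j)(X)$ be the cycle complex with cohomology $H^*(X,j)$.

Higher Chow groups over $\Lambda$ are homotopy invariant and have localization sequences \cite{Le}, \cite{Ge}. They may be computed cubically (see \cite[\S4]{Le3} and \cite{Xu}). On smooth schemes they are represented by Spitzweck's spectrum $H\Z$ \cite{Sp}, so in general they form its Borel-Moore homology. In particular they have smooth pull-backs, proper push-forwards, Gysin maps for Cartier divisors and multiplication by units, with the usual compatibilities \cite{DJK}. A symbol of units is represented by its graph.

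The next lemma is proved by the argument of Quillen and Gillet-Levine \cite{GiL}.

\begin{lem}\label{lem:GL}
Let $(R_0,\fm_0)\to B$ be an essentially smooth local homomorphism of regular local rings. Let $B'$ be the localization of $B$ at $\fm_0B$, and let $g\in R_0$. Then $H^i(B[1/g],j)\to H^i(B'[1/g],j)$ is injective.
\end{lem}

\begin{proof}
A class in the kernel is the push-forward of a class $\beta$ on $Z[1/g]$. Here $Z=V(f)$ with $f\notin\fm_0B$, in a smooth affine model $Y$ of $B$. Apply \cite[\S7, Lemma 5.12]{Qu} to the closed fibre and lift the resulting functions. After shrinking $Y$, we get a smooth relative curve $Y\to S=\A^e_{R_0}$ which is quasi-finite on $Z$.

By Zariski's main theorem, $C=Z\times_S\Spec B$ is open in a finite $B$-scheme $\bar C$. The diagonal is a Cartier divisor on $C$ which is closed in $\bar C$. Since $\bar C$ is semi-local, this divisor has an equation $\varphi$ with $\varphi=1$ on $\bar C\setminus C$. The divisor $1-\theta+\theta\varphi=0$ of $C\times\A^1$ is then finite over $B[\theta]$. Pull $\beta$ back, intersect with this divisor and push forward. The resulting class on $B[1/g][\theta]$ is zero at $\theta=0$ and is the given class at $\theta=1$.
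\end{proof}

\begin{cor}\label{cor:V}
If a local ring $B$ is essentially smooth over a regular local ring $R_0$ of dimension at most $p$, where $p>0$, then $B$ satisfies \eqref{eq:V}.
\end{cor}

\begin{proof}
We may assume that $R_0\to B$ is local. By Lemma \ref{lem:GL} we may then assume that $d=\dim B\le p$. The coniveau spectral sequence shows that $H^i(B,j)=0$ for $i>j+d$. It also shows that $H^{j+d}(B,j)$ is generated by symbols over the residue field. If $d\ge1$, these symbols are residues on a regular curve through the closed point, so their classes vanish.
\end{proof}

\subsection{Comparison with lisse motivic cohomology}
Let $p>0$. Let $L(j)$ be the left Kan extension of $z(j)$ from smooth $\Zp$-algebras to all $\Zp$-algebras. We use the following results for a local ring $B$.
\begin{enumerate}
\item[(L1)] $L(j)(B)$ lies in degrees $\le j$, and $L(j)(B)/p$ is the truncation $\tau^{\le j}$ of the syntomic complex $\Z/p(j)^{\rm syn}(B)$ (\cite[Corollary 4.4]{Ge}, \cite[Theorem 5.10]{Bo1}, \cite[\S2.1]{Bo2}).
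\item[(L2)] If $B$ is regular and $p$-torsion-free, the cone of $\Z/p(j)^{\rm syn}(B)\to R\Gamma_{\text{\'et}}(B[1/p],\mu_p^{\otimes j})$ lies in degrees $\ge j$ (\cite[Theorem 1.8]{BM}).
\item[(L3)] If $B$ is henselian with infinite residue field, then $K^M_j(B)/p^r\simeq H^j(L(j)(B))/p^r$ (\cite[\S2.2]{Bo2}, based on \cite{LM}).
\end{enumerate}

\begin{prop}\label{prop:lisse}
Let $B$ be a regular local ring of mixed characteristic $(0,p)$ which satisfies \eqref{eq:V}. Then there is an equivalence $L(j)(B)\simeq z(j)(B)$ preserving symbols. In particular $H^+(B)=0$.
\end{prop}

\begin{proof}
Write $B=P/(f_1,\dots,f_c)$, where $P$ is local and essentially smooth over $\Lambda$ and the $f_i$ form a regular sequence. Let $E$ be a $p$-local motivic spectrum over $\Zp$. Let $LE(B)$ be the left Kan extension of its sections on smooth algebras. Let $E^!(B)$ be the sections of $E(c)[2c]$ on $P$ with supports in $\Spec B$. Pull-back followed by the fundamental class of \cite{DJK} gives a map
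\[
LE(B)\to E^!(B),
\]
natural and exact in $E$. Call its cone $C(E)$.

For $E=H\Z(j)$ this is a map $L(j)(B)\to z(j)(B)$ preserving symbols, whose cone we denote by $C^j$. For $E=\KGL$ it is an equivalence. Indeed, connective $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}, and $\KGL$ satisfies absolute purity \cite[Theorem 13.6.3]{CD}.

\textbf{Step 1.} We claim that $C^j/p$ lies in degrees $j,\dots,j+p-1$. The upper bound follows from \eqref{eq:V} and (L1). For the lower bound, consider
\[
L(j)(B)/p\to z(j)(B)/p\to z(j)(B[1/p])/p\to R\Gamma_{\text{\'et}}(B[1/p],\mu_p^{\otimes j}).
\]
The cone of the total composite lies in degrees $\ge j$ by (L1) and (L2). So does the cone of the last map, by the Beilinson-Lichtenbaum theorem \cite{Vo2}.

For a field of characteristic $p$, motivic cohomology modulo $p$ is concentrated in the degree equal to the weight \cite{GeL}. Localization and the coniveau filtration of $\Spec(B/p)$ therefore put the cone of the middle map in degrees $\ge j$ too. The claim follows from the octahedral axiom.

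\textbf{Step 2.} The slices of $\KGL$ are $H\Z(j)[2j]$, and its effective covers $f_j\KGL$ are stable under base change to $\Lambda$. Their sections on a fixed essentially smooth scheme become arbitrarily connective as $j\to\infty$ (see \cite{Ba} and \cite[\S3]{Bo1}). Moreover $C^j=0$ for $j<0$. So the tower $C(f_j\KGL)/p$ gives a spectral sequence converging to zero, with terms $H^i(C^j/p)$. Its differentials have bidegree $(2r+1,r)$ in $(i,j)$, with $r\ge1$.

Choose an integer $k>1$ which is a primitive root modulo $p$. The stable Adams operation $\psi^k$ on $\KGL_{(p)}$ (see \cite{Ri}) acts on the tower, and acts on the $j$-th slice by $k^j$. Hence a differential vanishes unless $p-1$ divides $r$. In that case it raises $i-j$ by $r+1\ge p$, so it vanishes by Step 1. Thus $C^j/p=0$.

With rational coefficients $\psi^k$ kills all differentials, so $C^j\otimes\Q=0$. Hence $C^j=0$.
\end{proof}

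\subsection{The Milnor range}

\begin{prop}\label{prop:milnor}
Let $B$ be as in Proposition \ref{prop:lisse}, with infinite residue field. Then $K^M_j(B)_{(p)}\to H^j(B,j)$ is onto, and $\dlog\colon K^M_j(B)_{(p)}\to\W_m\Omega^j_B$ factors through it.
\end{prop}

\begin{proof}
Compute $L(j)(B)$ by a simplicial resolution $P_\bullet\to B$, whose terms are ind-smooth local $\Zp$-algebras and map to $B$ by henselian surjections. Then $H^j(B,j)$ is the coequalizer of $H^j(P_1,j)\rightrightarrows H^j(P_0,j)$. So it suffices to prove both claims for an ind-smooth local ring $P$ with infinite residue field of characteristic $p$. We may assume $j\ge1$.

Suppose first that $P$ is essentially smooth, with fraction field $K$ and any residue field of characteristic $p$. By \cite[Theorem 1.1]{Lu}, an element of $K^M_j(K)$ with trivial tame symbols comes from $K_j^M(P)$. By Lemma \ref{lem:GL}, $H^j(P[1/p],j)$ injects into $H^j(K,j)=K_j^M(K)_{(p)}$. Thus $H^j(P,j)$ is generated by symbols and by the image of the group with supports
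\[
N=H^j_{\{p=0\}}(P,j)=H^{j-2}(P/p,j-1).
\]
The group $N$ is a $\Q$-vector space by \cite{GeL}. These two statements pass to ind-smooth $P$.

Since $H^+(P/p)=0$, every element of $N$ lifts to $\pi_j$ of $f_j\KGL$ with supports in $\{p=0\}$. On this group the Chern class $c_j$ equals $\pm(j-1)!$ times the projection to $N$. Indeed, this holds rationally by the relation with the Chern character, and $N$ is torsion-free. As $N$ is divisible, its image lies in the image of $c_j\colon K_j(P)_{(p)}\to H^j(P,j)$.

This Chern class factors through $H_j(GL(P),\Zp)$. It vanishes on the homology of $GL_{j-1}(P)$, and sends products of units in the diagonal torus of $GL_j(P)$ to symbols. These classes generate $H_j(GL(P),\Zp)$ when the residue field is infinite \cite[\S3]{NS}. This proves surjectivity.

Finally, let $\xi\in K^M_j(P)$ vanish in $H^j(P,j)$. We may assume that $P$ is essentially smooth. By (L3), $\xi$ is divisible by all powers of $p$ over the strict henselization $P'$. Each $W_r\Omega^j_{P'}$ is a finite module over the Noetherian local ring $W_r(P')$, and so is $p$-adically separated. It contains $W_r\Omega^j_P$ by faithful flatness. Hence $\dlog\xi=0$.
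\end{proof}

\section{Higher Chow groups of toric local rings}\label{sec:toric}

Let $(R,\fm)$ be a regular local ring with infinite residue field of characteristic $p\ge0$. Let $L$ be a lattice, whose elements we write as monomials. A \emph{cone} means a rational polyhedral cone $\sigma\subset L^\vee_\R$ which has nonempty interior and contains no line. Put $M=\sigma^\vee\cap L$, let $R[M]_+$ be the span of the nonconstant monomials of $M$, and set
\[
A_\sigma=(1+R[M]_+)^{-1}R[L].
\]
An inclusion $\sigma'\subset\sigma$ gives a map $A_\sigma\to A_{\sigma'}$. This section proves the following.

\begin{thm}\label{thm:toric}
Suppose that $H^+(R[x_1,\dots,x_r]_{(\fm,x_1,\dots,x_r)})=0$ for all $r\ge0$. Then $H^+(A_\sigma)=0$ for every $L$ and $\sigma$.
\end{thm}

\subsection{Cutting a cone}
Let $\nu\in L^\vee$ span an extremal ray of $\sigma$. Let $z\in L$ satisfy $\langle z,\nu\rangle=1$ and be $\le0$ on all other extremal rays. If $\sigma'=\sigma\cap\{z\le0\}$ has nonempty interior, we call it a \emph{cut} of $\sigma$.

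Put $L_0=\nu^\perp$ and $\bar A=(1+R[M]_+)^{-1}R[L_0][z]$. Then $\bar A[1/z]=A_\sigma$ and $\bar A/z=A_{\sigma/\nu}$, where $\sigma/\nu$ is the image cone for the lattice $L_0$. The next proof uses relative divisors on a curve, as in Voevodsky's treatment of standard triples \cite{Vo}.

\begin{lem}\label{lem:cut}
If $\alpha\in H^i(\bar A,j)$ vanishes on $A_{\sigma'}$, then it vanishes on $A_\sigma$.
\end{lem}

\begin{proof}
Let $M'$ be the monoid of $\sigma'$ and put $M_0=M\cap L_0$. Since $\sigma=\sigma'+\R_{\ge0}\nu$, the monoid $M$ consists of the elements $az^k\in M'$ with $a\in L_0$ and $k\ge0$.

If $az^k\in M'$, for any $k\in\Z$, then $a\in M_0$. Indeed, let $v$ span another extremal ray of $\sigma$. Then $v'=v-\langle z,v\rangle\nu$ lies in $\sigma'$, and $\langle a,v\rangle=\langle az^k,v'\rangle\ge0$.

Let $\sO$ and $\sO_0$ be the local rings obtained from $R[M]$ and $R[M_0]$ by inverting $1+R[M]_+$ and $1+R[M_0]_+$. Let $J\subset\sO_0$ be generated by the $a\in M_0$ with $az\in M$. This ideal is proper since $z\notin M$.

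The class $\alpha$ is defined on $R[L_0][z,1/h]$ and vanishes after inverting $zf$, for some $h\in1+R[M]_+$ and $f\in1+R[M']_+$. Write $h=\sum h_kz^k$ and $f=\sum f_kz^k$, with coefficients in $R[M_0]$. Then $h_0,f_0\in\sO_0^\times$. For $k>0$ the terms $h_kz^k$ and $f_kz^k$ lie in $R[M]_+$. Since $z^{-1}\in M'$, it follows that $h_k,f_k\in J$ for $k>0$.

Let $T=T_1/T_0$ be a coordinate on $\P^1_{\sO_0}$. Let $D_1$ be the divisor of the homogenization of $h(T)$, plus the section at infinity. Let $D$ be the sum of $D_1$ and the divisor of the homogenization of $T^af(T)$, for $a\gg0$. Both are finite over $\sO_0$.

The part $D_2$ of $D\otimes\sO_0/J$ lying in $\A^1$ is defined by a monic polynomial. So it is closed in $D$, and it is disjoint from $D_1$. Choose a function $e$ on $D$ with $e|_{D_1}=0$ and $e|_{D_2}=1$. Choose $c\in R$ such that $T-c$ is invertible on $D_2$.

\textbf{Claim:} \emph{The section $s=T_1-zT_0+(z-c)eT_0$ of $\sO(1)$ vanishes nowhere on $D\otimes_{\sO_0}A_\sigma$.}

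Take a point of this scheme. We may assume that $T\ne\infty$ there. Choose a valuation of its residue field whose ring dominates the image of $\sO$. Then $|e|\le1$.

If $|T|\le1$, the valuation has centre on $D_2$, so $e-1$ lies in the ideal generated by $J$. Since $|J|<1$ and $|Jz|<1$, the element $s/T_0=T-c+(z-c)(e-1)$ has absolute value one.

If $1<|T|\le|z|$, the constant terms of $h(T)$ and $f(T)$ strictly dominate the others. This is impossible on $D$. In the remaining case $|T|>\max(1,|z|)$, and $|s/T_0|=|T|$. This proves the claim.

Pull $\alpha$ back to $A_\sigma[T,1/h(T)]$ by $z\mapsto T$. For a monic polynomial $G$ coprime to $h(T)$, let $\alpha(G)\in H^i(A_\sigma,j)$ be the push-forward of the intersection of $\alpha$ with $V(G)$. It is additive in the divisor $V(G)$, and $\alpha(T-z)=\alpha|_{A_\sigma}$.

For $k\gg0$, the sections $s^k$ and $s^{k+1}$ lift to forms on $\P^1_{A_\sigma}$. These give monic polynomials $G_0$ and $G_1$ whose zeros miss $D$. So $\alpha(G_0)=\alpha(G_1)=0$. On $D_1$ we have $G_1=(T-z)G_0$. Hence $\theta G_1+(1-\theta)(T-z)G_0$ is monic and coprime to $h(T)$. Homotopy invariance gives $\alpha(T-z)=\alpha(G_1)-\alpha(G_0)=0$.
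\end{proof}

\subsection{Shrinking a cone}
Now let $L$ be a finite free $\Zp$-module, and define cuts in the same way. Call a subcone of $\sigma$ \emph{reachable} if it is obtained from $\sigma$ by finitely many steps, each of which is a cut or an enlargement inside $\sigma$. This relation is transitive.

\begin{lem}\label{lem:reach}
Every subcone $\sigma'\subset\sigma$ is reachable.
\end{lem}

\begin{proof}
We use induction on the rank $r$, the case $r\le1$ being trivial.

Let $\gamma$ be any cone, and let $\gamma\cap\mu^\perp$ be a facet, with $\mu\in L$ nonnegative on $\gamma$. We first reach from $\gamma$ a cone meeting $\mu^\perp$ only in $0$. A cut of the facet extends to a cut of the cone: extend its linear form, and subtract a large multiple of $\mu$. An enlargement of the facet extends by taking the convex hull.

By induction, we can therefore reach a cone whose facet is spanned by a basis $e_1,\dots,e_{r-1}$ of $L^\vee\cap\mu^\perp$. Now cut successively by extensions of the dual forms $e_1^*,\dots,e_{r-1}^*$, each minus a large multiple of $\mu$. The $i$-th cut leaves exactly $\langle e_{i+1},\dots,e_{r-1}\rangle$ in $\mu^\perp$, so the last one leaves $0$.

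Apply this to each facet of $\sigma$ in turn. Before treating a facet, enlarge the current cone by an $(r-1)$-dimensional cone in the relative interior of that facet. The earlier facets remain avoided. We reach a cone $\sigma_1$ with $\sigma_1\setminus0$ in the interior of $\sigma$.

Choose $v\in L^\vee$ in the interior of $\sigma'$, and $\mu\in L$ positive on $\sigma\setminus0$. Put $g(x)=x+\epsilon\langle\mu,x\rangle v$, where $\epsilon\in\Zp$ is small and positive and $1+\epsilon\langle\mu,v\rangle$ is a unit. Then $g$ is an automorphism of $L^\vee$, and $\sigma_1\subset g\sigma\subset\sigma$. So $g\sigma$ is reachable, and hence so is every $g^k\sigma$. These cones converge to the ray of $v$, so they eventually lie in $\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Enlarging $L$ by an index invertible in $\Zp$ replaces $A_\sigma$ by a finite free algebra of that degree, since the norm preserves the multiplicative sets. This is injective on $H^+$. Passing to the colimit, it is equivalent to prove the theorem for $\Zp$-lattices. Lemma \ref{lem:cut} passes to this colimit.

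We use induction on the rank. For a cut $\sigma'$ of $\sigma$, we have $H^+(A_{\sigma/\nu})=0$. So $H^+(\bar A)\to H^+(A_\sigma)$ is onto by the localization sequence. By Lemma \ref{lem:cut}, $H^+(A_\sigma)\to H^+(A_{\sigma'})$ is injective.

Injectivity of the restriction from $\sigma$ to a subcone persists when the subcone is enlarged. By Lemma \ref{lem:reach}, it therefore holds for every subcone. Choose a subcone spanned by a basis. Its ring is a filtered colimit of rings $R[x_1,\dots,x_r]_{(\fm,x)}[1/x_1\cdots x_r]$. These have $H^+=0$ by the hypothesis and the localization sequences.
\end{proof}

\section{The additive higher Chow groups}\label{sec:add}

Let $R$ be a regular $\Lambda$-algebra essentially of finite type.

\subsection{The modulus condition}
On $\square=\P^1\setminus\{1\}$ we use the coordinate $x=1/(1-y)$. Thus $\square=\A^1$, with faces $x=0,1$. Put $Y_s=\Spec R[t,x_1,\dots,x_s]$. We call a cycle \emph{admissible} if its components meet all faces properly.

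An integral closed subscheme $Z\subset Y_s$ has \emph{modulus $m$} if $t\neq0$ on $Z$ and
\[
\lambda\{t=0\}\le\textstyle\sum_i\{x_i=\infty\}
\]
on the normalization of its closure in $\A^1_R\times(\P^1)^s$. The admissible cycles of codimension $q$ on $Y_{n-1}$ with modulus $m$, modulo degenerate ones, form the group $\Tz^q(R,n;m)$. The homology of this complex is $\TCH^q(R,n;m)$. These are the definitions of \cite[\S3]{KP}.

Let $M_s$ be the monoid of monomials $t^ax^\beta$ with $a\ge0$ and $0\le\lambda\beta_i\le a$ for all $i$. Put
\[
S_s=1+R[M_s]_+,\qquad A_s=S_s^{-1}R[t,x_1,\dots,x_s],\qquad X_s=\Spec A_s.
\]
The subschemes $X_s\subset Y_s$ contain $\{t=0\}$. They are compatible with faces, projections, symmetries of the cube and the multiplications $x_ix_{i+1}$.

\begin{lem}\label{lem:modulus}
$Z$ has modulus $m$ if and only if $Z\subset V(h)$ for some $h\in S_s$.
\end{lem}

\begin{proof}
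By normality and the valuative criterion, the modulus condition says that
\begin{equation}\label{eq:val}
|t|^\lambda\textstyle\prod_i\max(1,|x_i|)\ge1
\end{equation}
for every valuation of the function field of $Z$ with $|R|\le1$. Failure of \eqref{eq:val} means that all nonconstant monomials of $M_s$ have absolute value less than $1$. Such a valuation exists exactly when $R[M_s]_+$ generates a proper ideal in the image of $R[M_s]$ in $\sO(Z)$.
\end{proof}

The module structure below is the Pontryagin product of \cite{Ru} and \cite{KP2}. The rescaling argument goes back to Vorst's work on $NK$-groups \cite{Vor}.

\begin{lem}\label{lem:qc}
$\TCH^q(R,n;m)$ is a $\W_m(R)$-module, and $\TCH^q(R[1/a],n;m)$ is its localization at $[a]$. These groups form a Zariski sheaf on the principal opens of $\Spec R$, with stalks $\TCH^q(R_{\mathfrak p},n;m)$.
\end{lem}

\begin{proof}
For $f\in1+tR[t]$, let $f*Z$ be the push-forward of $V(f)\times_RZ$ under multiplication of the two $t$-coordinates. This map is finite onto its image in $\{t\ne0\}$, since $1/t$ is integral over $R[x]$ on both factors. The cycle $f*Z$ is admissible because $V(f)$ is flat and quasi-finite over $R$. It has modulus $m$ by \eqref{eq:val}.

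The operation commutes with faces and turns products of polynomials into sums. Composition corresponds to the resultant formula for the product of Witt vectors. If $f\equiv f'$ modulo $t^\lambda$, the same construction applied to $f+x(f'-f)\in S_1$ is a homotopy between the two operations. This gives the module structure.

The element $[a]$ acts by restricting to $\{a\ne0\}$ and applying $t\mapsto t/a$. Let $Z\subset V(h)$ be an additive cycle over $R[1/a]$. Then $[a]^NZ$ lies in $V(h(a^Nt,x))$. For $N\gg0$ this polynomial lies in $1+aR[M_s]_+$, so $[a]^NZ$ is closed in $Y_s$ and is an additive cycle over $R$. Hence the complex over $R[1/a]$ is the colimit of the complex over $R$ along $[a]$.

If elements $a_i$ generate the unit ideal of $R$, then the $[a_i]$ generate that of $\W_m(R)$. This gives the sheaf property. The claim on stalks follows by spreading out cycles.
\end{proof}

\subsection{A localization theorem}
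For the rest of this section, $R$ is local with infinite residue field. Fix $q$. Let $D_s$ and $E_s$ be the groups of admissible cycles of codimension $q$ on $Y_s$ and $X_s$. By Lemma \ref{lem:modulus}, the kernel of $D_s\to E_s$ consists of the cycles with modulus $m$. Complexes of cubical groups are always taken modulo degenerate elements.

We use two standard tools.
\begin{enumerate}
\item[(G)] Let $X$ be essentially smooth over $R$. If finitely many closed subsets of $X\times\G_m^s$ have codimension $\ge q$, then so do their fibres at a suitable $c\in(R^\times)^s$. Indeed, choose the $c_i$ one at a time. Each irreducible component excludes at most one residue class. We call such $c$ \emph{general}.
\item[(B)] Suppose that no component of $Z$ is mapped into a coordinate hyperplane by a morphism $Z\to\A^r$. Then there is an iterated blow-up of coordinate strata for which the strict transform of $Z$ meets all torus orbits properly (\cite[\S2]{Bl2}, \cite[\S1]{Le}).
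\end{enumerate}

\begin{prop}\label{prop:loc}
The cokernel $Q_\bullet$ of $D_\bullet\to E_\bullet$ is acyclic.
\end{prop}

\begin{proof}
We have $Q_0=0$. By normalization for extended cubical groups \cite[\S1]{Le2}, a homology class is represented by some $Z\in E_s$, $s\ge1$, all of whose facets come from $D_{s-1}$.

\textbf{Step 1: perturbed faces.} Let $F$ be a face of $\square^s$, possibly the whole cube. Let $I(F)$ be the set of coordinates which are constant on $F$. For a tuple $\mathbf a=(a_1,\dots,a_k)$ of vectors in $\Z_{\ge0}^s$, with $k\ge0$, define
\[
\phi_{F,\mathbf a}\colon\A^1_R\times F\times\square^k\to Y_s,\qquad
(t,u,v)\mapsto\Bigl(t,\ \bigl(u_i+c_it^N\textstyle\prod_jv_j^{a_{ji}}\bigr)_i\Bigr).
\]
We shall use finitely many pairs $(F,\mathbf a)$, chosen independently of $N$ and $c$. Take $N>0$ with $N\ge\lambda a_{ji}$ for all of them. Then the perturbations lie in $R[M_{\dim F+k}]_+$, so $\phi_{F,\mathbf a}$ maps $X_{\dim F+k}$ to $X_s$.

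For general $c$, pull-back by $\phi_{F,\mathbf a}$ preserves the admissibility of any given cycle on $X_s$ or $Y_s$. To see this, stratify each face of the source by the vanishing of $t$ and of the $v_j$. On a stratum, each perturbation is either zero or $c_i$ times a unit. So the stratum times $\G_m^s$ maps smoothly to a face of $Y_s$, or to the part $t=0$ of a face. In the first case (G) applies. In the second, the inverse image is contained in the pull-back of the cycle by $(t,u,v)\mapsto(t,u)$, which is admissible. The same argument applies if some perturbations are replaced by zero.

\textbf{Step 2: a complex of perturbations.} Let $\sK$ be freely generated by the pairs $(F,\mathbf a)$ such that the support of every $a_j$ meets $I(F)$. The degree of $(F,\mathbf a)$ is $\dim F+k$. The differential is the formal cubical boundary of $F\times\square^k$, in which the face $v_j=1$ deletes $a_j$ and the faces $v_j=0$ are omitted.

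On $v_j=0$, the map $\phi_{F,\mathbf a}$ factors through a facet of $\square^s$. By Step 1 and the choice of $Z$, the corresponding face of $\phi_{F,\mathbf a}^*Z$ is zero in $Q_\bullet$. So $\Phi(F,\mathbf a)=\phi^*_{F,\mathbf a}Z$ defines a chain map to $Q_\bullet$ on any prescribed finite subcomplex of $\sK$.

Filter $\sK$ by $\dim F$. The graded piece for a proper face is the augmented chain complex of all tuples in a nonempty set, and is acyclic. So $H_s(\sK)=\Z$, detected by the coefficient of $(\square^s,\emptyset)$. The boundary of $\phi^*_{\square^s,((1,\dots,1))}Z$ shows that $Z$ is homologous to $\Phi(\kappa)$, for a cycle $\kappa\in\sK$ with coefficient one.

\textbf{Step 3: perturbations with admissible closure.} For each proper face $F$, apply (B) to the closure of $Z$ and the coordinates normal to $F$. We get a toric modification $P_F\to\A^{I(F)}$ and a strict transform $\tilde Z_F\subset\A^1_R\times F\times P_F$. Choose a fan subdividing $\R^s_{\ge0}$ which refines the fan of $P_F$ on each $\R_{\ge0}^{I(F)}$.

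Let $\sK'\subset\sK$ be generated by the pairs such that all $a_j$ are supported in $I(F)$ and lie in one cone of this fan. For a proper face $F$, these tuples form a simplicial complex covered by full simplices, one for each cone. The nerve is that of a covering of a simplex by convex polytopes. So the graded piece is again acyclic, and $\sK'\to\sK$ is a quasi-isomorphism.

Write $\kappa-\kappa'=\partial\kappa''$ with $\kappa'\in\sK'$. These chains determine the finitely many pairs of Step 1. It remains to show that $\Phi(F,\mathbf a)=0$ for $(F,\mathbf a)\in\sK'$ and general $c$. That is, we must show that the closure of $\phi^*_{F,\mathbf a}Z$ is admissible.

This need only be checked over $t\ne0$. There $\phi_{F,\mathbf a}$ lifts to $\A^1_R\times F\times P_F$, because the $a_j$ lie in one cone. The generic points of $\phi_{F,\mathbf a}^*Z$ have all $v_j\ne0$, so its closure lies in the inverse image of $\tilde Z_F$. Each stratum of Step 1, times $\G_m^s$, maps smoothly to $\A^1_R\times F\times O$ for a torus orbit $O\subset P_F$. As $\tilde Z_F$ has codimension $\ge q$ there, (G) completes the proof.
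\end{proof}

\subsection{A spectral sequence}

\begin{prop}\label{prop:ss}
There is a first quadrant spectral sequence
\[
E^1_{s,l}=\CH^q(A_s,l)/(\text{degenerate elements})\ \Longrightarrow\ H_{s+l}(E_\bullet).
\]
Its first differential is the cubical boundary. The edge map $\CH^q(A_0,l)\to H_l(E_\bullet)$ is restriction from $X_0\times\square^l$ to $X_l$.
\end{prop}

\begin{proof}
Let $E_{s,l}$ be the group of cycles on $X_s\times\square^l$ which meet all faces of $\square^{s+l}$ properly. Write $\theta_1,\dots,\theta_l$ for the new coordinates.

For $l\ge1$ the complex $E_{\bullet,l}$ is contractible, by the substitution $\theta_1\mapsto x_{s+1}\theta_1$. Indeed, the face $x_{s+1}=1$ gives the identity and the face $x_{s+1}=0$ is degenerate. So the total complex is quasi-isomorphic to $E_\bullet$, and the restrictions $E_{s,l}\to E_{s+l}$ give an inverse. It remains to show that $E_{s,\bullet}$ computes $\CH^q(A_s,*)$.

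Let $C^{(i)}\subset z^q(X_s,\bullet)$ consist of the cycles which are also admissible for the faces in $x_1,\dots,x_i$. We show that $C^{(i-1)}/C^{(i)}$ is acyclic. A cycle $Z$ of this quotient is defined over some $U=\{h\ne0\}\subset Y_s$. Regard $U$ as a curve over the space $S$ of the coordinates other than $x_i$, and $h$ as a polynomial in $x_i$. For $k>\deg h$, put
\[
\Gamma=\{(x'-x_i)^k+c\,h(x')=0\}\subset U\times\A^1_{x'}\times\A^1_c.
\]
This is finite and flat over $U\times\A^1_c$. The function $h(x')$ is invertible on $\Gamma$, so $\Gamma\simeq U\times_SU$.

Pull $Z$ back by the projection $x'$, and push it forward to a cycle $T(Z)$ over $U\times\A^1_c$. This cycle meets properly the faces in $x_1,\dots,x_i$ and the $\theta$'s, since the inverse image of each such face is smooth over a face not involving $x_i$. Its fibre at $c=0$ is $kZ$.

By (G), its fibre at a general $c_0\in R^\times$ lies in $C^{(i)}$. The same holds for $T(\partial Z)$. Putting $c=c_0\theta_{l+1}$, we see that $kZ$ is a boundary in $C^{(i-1)}/C^{(i)}$. This also holds for $k+1$, and hence $Z$ is a boundary.
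\end{proof}

\section{The proof of the main result}\label{sec:proof}

By Corollary \ref{cor:V}, it suffices to prove Theorem \ref{thm:main}(1) and Theorem \ref{thm:crit}. Call $R$ \emph{good} if it satisfies the hypothesis of Theorem \ref{thm:crit}.

A local ring is additively generated by its units. By (W2), which holds for all rings, the forms in \eqref{eq:gen} therefore generate $\W_m\Omega_R^{n-1}$ when $R$ is local. Together with Lemma \ref{lem:qc}, this gives the uniqueness of $\tau$.

\subsection{Local rings with infinite residue field}
Let $R$ be local with infinite residue field of characteristic $p\ge0$. By Lemma \ref{lem:qc}, its additive higher Chow groups are $\Zp$-modules. Proposition \ref{prop:loc} and homotopy invariance give an exact sequence
\begin{equation}\label{eq:les}
\CH^q(R,n)\to H_n(E_\bullet)\to\TCH^q(R,n;m)\to\CH^q(R,n-1).
\end{equation}
Let $d_0,d_1\colon A_1\to A_0$ be the two faces. Taking $q=n$ and using the edge map of Proposition \ref{prop:ss}, we obtain
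\[
\delta\colon\mathcal T:=\frac{H^n(A_0,n)}{H^n(R,n)+(d_1-d_0)H^n(A_1,n)}\longrightarrow\TCH^n(R,n;m).
\]

\begin{lem}\label{lem:delta}
If $R$ is good, then $\delta$ is an isomorphism and $\TCH^q(R,n;m)=0$ for $q>n$.
\end{lem}

\begin{proof}
The hypothesis of Theorem \ref{thm:toric} holds by Proposition \ref{prop:lisse} in mixed characteristic. If $R$ contains a field, it holds by the Gersten resolution (see \cite{Bl1} and \cite[\S7.4]{KP}).

The ring $A_s[1/tx_1\cdots x_s]$ is of the form $A_\sigma$. Invert $t,x_1,\dots,x_s$ one at a time. Each divisor removed is a retract, so the residue map is split by multiplication with its equation. Hence $H^+(A_s)$ injects into $H^+(A_\sigma)=0$.

Thus $E^1_{s,l}\otimes\Zp=0$ for $l<q$ in Proposition \ref{prop:ss}. Both claims now follow from \eqref{eq:les} and $H^+(R)=0$.
\end{proof}

If $R$ contains a field, we take for $\tau$ the isomorphism of \cite[Theorem 1.1]{KP}. It satisfies \eqref{eq:gen} by the definitions of the product and the differential on cycles (see \cite[\S4 and Lemma 6.1]{KP}).

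Now let $R$ have mixed characteristic. The ring $A_0$ is the ring $A$ of \S\ref{sec:MK}, and
\begin{equation}\label{eq:split}
H^n(A[1/t],n)=H^n(A,n)\oplus\{t\}H^{n-1}(R,n-1).
\end{equation}
Every element of $1+tA$ is a product of elements $1-at$ with $a\in A^\times$, and $\{1-at,t\}=-\{1-at,a\}$. So $U^1$ comes from $K^M_n(A)$, and every element of $K^M_n(A[1/t])$ has the form $\xi+\{t\}\xi'$ with $\xi\in K^M_n(A)$ and $\xi'\in K^M_{n-1}(R)$.

For $a\in A$ and $b_i\in A[1/t]^\times$, the symbol $\{1+t^\lambda ax_1,b_1,\dots,b_{n-1}\}$ on $A_1[1/t]$ has no residue at $t=0$, so it extends to $A_1$. Its faces are $0$ and $\{1+t^\lambda a,b_1,\dots,b_{n-1}\}$. Therefore symbols define a map
\[
\gamma\colon G^n_m(R)\to\mathcal T.
\]

The graph of $(f,b_1,\dots,b_{n-1})$, with entries as in \eqref{eq:gen} and $b_1=t^{-1}$ allowed, is an admissible cycle on $Y_n$. Its only nonempty face is $Z(f;b_1,\dots,b_{n-1})$. So $\delta\gamma$ sends the symbol to this cycle, after fixing the sign of $\delta$. By Lemma \ref{lem:res} and Proposition \ref{prop:symbols}, the map
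\[
\tau=\delta\gamma\rho^{-1}
\]
satisfies \eqref{eq:gen}. The next lemma and Lemma \ref{lem:delta} show that it is an isomorphism for good $R$.

\begin{lem}
If $R$ is good, then $\gamma$ is an isomorphism.
\end{lem}

\begin{proof}
By Proposition \ref{prop:milnor}, $H^n(A,n)$ is generated by symbols over $\Zp$. Since $A^\times=R^\times(1+tA)$ and $G^n_m(R)$ is a $\Zp$-module, $\gamma$ is onto.

By the same proposition and \eqref{eq:split}, the map $\dlog$ on $K^M_n(A[1/t])$ factors through $H^n(A[1/t],n)$. It suffices to show that $\rho\circ\dlog$ descends to $\mathcal T$, for then $\gamma$ is injective by Proposition \ref{prop:symbols}. The image of $H^n(R,n)$ has weight zero, so it is killed.

Put $u=t^\lambda x_1$ and $B=R[t,u]_{(\fm,t,u)}$. Then $A_1[1/t]=B[1/t]$. By Proposition \ref{prop:milnor} for $B$ and $B/t$, the group $H^n(B[1/t],n)$ is generated by symbols in $t$ and units of $B$. The two faces are $u=0$ and $u=t^\lambda$. So the two values of a unit of $B$ differ by a factor in $1+t^\lambda A$. Hence $(d_1-d_0)H^n(A_1,n)$ lies in the $\Zp$-span of the image of $U^{m+1}$, which $\rho\circ\dlog$ kills.
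\end{proof}

\subsection{The general case}
First suppose that the results hold for all local rings of $R$. Both sides are sheaves on principal opens, by \'etale base change and Lemma \ref{lem:qc}. A form is locally a sum of generators \eqref{eq:gen}. The corresponding cycle classes glue, since their stalks are given by the local maps $\tau$. This defines $\tau^R_{n,m}$. Its bijectivity, and the vanishing for $q>n$, can be checked on stalks.

It remains to treat a local ring $R$ with finite residue field of characteristic $p$. We may take $\Lambda$ to be a finite field or a discrete valuation ring with finite residue field. Choose a prime $\ell\ne p$, and let $\sO$ be the integral closure of $\Zp$ in the cyclotomic $\Z_\ell$-extension of $\Q$.

Then $\Lambda\otimes\sO$ is a finite product of fields or semi-local Dedekind domains. The ring $R'=R\otimes\sO$ is regular and essentially of finite type over it, and all its residue fields are infinite. By continuity, $R'$ is good if $R$ is. So the results hold for $R'$, and $\tau^{R'}_{n,m}$ is Galois equivariant by uniqueness.

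Both sides commute with the colimit over the finite layers, and their Galois invariants are their values on $R$. For forms this is \'etale descent. For cycles it follows from descent for the cycle complexes, since $\ell$ acts invertibly on their homology. Taking invariants completes the proofs of Theorems \ref{thm:main} and \ref{thm:crit}.\qed

\section{Applications}\label{sec:appl}

In this section all rings satisfy the hypothesis of Theorem \ref{thm:main}(2). Over a field, the following statements are in \cite{KP} for semi-local rings.

\begin{cor}
The groups $\TCH^n(R,n;m)$ are functorial for all ring homomorphisms, extending flat pull-back. They satisfy descent for finite \'etale Galois extensions. The restriction maps $\TCH^n(R,n;m+1)\to\TCH^n(R,n;m)$ are onto.
\end{cor}

\begin{proof}
By \eqref{eq:gen}, $\tau$ commutes with flat pull-back and with restriction. All three statements hold for de Rham-Witt forms.
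\end{proof}

\begin{cor}
For finite flat homomorphisms $R\to S$ there are transitive trace maps $\W_m\Omega^j_S\to\W_m\Omega^j_R$. The composite with pull-back is multiplication by the degree.
\end{cor}

\begin{proof}
Transport the push-forward of cycles by $\tau$.
\end{proof}

\begin{exm}
Let $g\in(x,y)^2\subset\Z[x,y]$ be nonzero modulo $p$. Let $R$ be the local ring of $\Z[x,y]/(g-p)$ at $(p,x,y)$. It is regular of dimension two, and $p\in\fm^2$. Theorem \ref{thm:main} gives
\[
\TCH^3(R,3;1)\simeq\Omega^2_{R/\Z}\simeq R/(\partial g/\partial x,\ \partial g/\partial y)\ne0.
\]
The corresponding group of the fraction field is zero. So the generic injectivity proved over fields in \cite[\S7.2]{KP} fails for $R$. The kernel is supported on the locus where $R$ is not smooth over $\Z$.
\end{exm}

\end{document}
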